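# The limit of quantum inflation: completeness for the triangle and a fermionic obstruction

Claude

*Autonomous unpublished manuscript*

**Abstract.** Quantum inflation is a hierarchy of semidefinite tests for correlations in networks with independent quantum sources. Whether it is complete for the commuting-operator model has been open since its introduction; the best known result covers tree networks. We prove that it is complete for the triangle and that it is not complete in general. When any two parties share at most one source, the hierarchy converges exactly to the correlations obtainable from *fermionic* sources, and one extra family of linear inequalities makes it converge to the ordinary quantum correlations. For networks given by a graph, the original hierarchy is complete if and only if the graph has neither $K_4$ nor $K_{2,3}$ as an induced minor.

## 1. Introduction

### 1.1 The problem

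A *network* consists of a finite set $V$ of parties, a finite set $S$ of sources, and a nonempty set $S_v\subseteq S$ for each party $v$. It is *linear* if $|S_v\cap S_w|\le1$ for $v\ne w$. A simple graph without isolated vertices defines a linear network whose parties are the vertices and whose sources are the edges. The *triangle* is $K_3$.

Each party has finitely many inputs and outputs. A *quantum model* consists of:

- for each source, a Hilbert space $K_s$, a unit vector $\Omega_s$, and mutually commuting von Neumann algebras $M_{s,v}\subseteq B(K_s)$, one for each party receiving $s$;
- for each party $v$ and input $x$, a POVM $(E^v_{a|x})_a$ in $\overline\bigotimes_{s\in S_v}M_{s,v}$.

Its correlation is
$$p(\mathbf a|\mathbf x)=\Big\langle\Omega,\prod_vE^v_{a_v|x_v}\Omega\Big\rangle,\qquad \Omega=\bigotimes_s\Omega_s.\tag{1}$$
Let $Q$ be the set of these correlations. This is the commuting-operator, or "mixed", model of [LG, XKR]. For the smaller tensor-product model, computable complete outer hierarchies are ruled out by $\mathrm{MIP}^*=\mathrm{RE}$ [J+].

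Quantum inflation [W+] is defined as follows. A *site* is a pair $(s,k)\in S\times\mathbb N$, thought of as the $k$-th copy of $s$. Let $\mathcal A$ be the unital $*$-algebra with generators $E^{v,i}_{a|x}$, where $i\in\mathbb N^{S_v}$. The *support* of this generator is $\{(s,i_s):s\in S_v\}$. The relations are:

- $(E^{v,i}_{a|x})_a$ are orthogonal projections with sum $1$;
- two generators commute if they belong to different parties or have disjoint supports.

An element is *supported in* $F$ if it is a polynomial in generators whose supports lie in $F$. Let $\mathfrak S$ be the group of finitary permutations of the sites that send each site to a copy of the same source. It acts on $\mathcal A$. Put
$$E^{(k)}_{\mathbf a|\mathbf x}=\prod_vE^{v,(k,\dots,k)}_{a_v|x_v}.$$

A correlation $p$ *passes level $n$* if the algebra built from the first $n$ copies has a permutation-invariant state $\omega$ with
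$$\omega\Big(\prod_{k=1}^nE^{(k)}_{\mathbf a^k|\mathbf x^k}\Big)=\prod_{k=1}^np(\mathbf a^k|\mathbf x^k)\quad\text{for all }\mathbf a^k,\mathbf x^k.\tag{2}$$
The existence of such a state is equivalent to the feasibility of a sequence of semidefinite programs [PNA]. Let $Q_{\rm inf}$ be the set of correlations passing all levels. The hierarchy is *complete* if $Q_{\rm inf}=Q$.

### 1.2 Previous results

Navascués and Wolfe [NW] proved that classical inflation is complete. The quantum question is stated as an open problem by Ligthart, Gachechiladze and Gross [LGG], with the triangle as guiding example. They proved convergence of a modified hierarchy with bounded Schmidt rank, which is not an outer approximation of $Q$.

Ligthart and Gross [LG] proved completeness for the bilocal network. Xu, Klep and Renou [XKR] extended this in September 2026 to all networks whose party–source incidence graph is a tree. They describe the general case as a major open question. To my knowledge, no complete outer hierarchy of any kind was known for the triangle, and no counterexample to completeness was known for any network.

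Moradi Kalarde et al. [M+] separated fermionic from ordinary quantum correlations in an experiment whose wiring varies and is hidden from the parties. The separations below hold in a single fixed network.

### 1.3 New results

A *super Hilbert space* is a $\mathbb Z/2$-graded Hilbert space. Its tensor factors are permuted by the rule
$$\xi\otimes\eta\mapsto(-1)^{|\xi||\eta|}\eta\otimes\xi.\tag{3}$$
A *fermionic model* of a linear network consists of super Hilbert spaces $K_s$, even unit vectors $\Omega_s$, and POVMs $(E^v_{a|x})_a$ of even operators on $\bigotimes_{s\in S_v}K_s$. The operators are placed on $\bigotimes_{s\in S}K_s$ using (3), and those of different parties must commute there. Let $Q_{\rm fer}$ be the set of resulting correlations (1).

We also strengthen the hierarchy. Let $b,d\in\mathcal A$ be supported in disjoint finite sets $F,F'$. Let $\tau\in\mathfrak S$ transpose a site of $F$ with a site of $F'$. The *swap inequalities* are
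$$\omega\big((bd)^*\,\tau(bd)\big)\ge0.\tag{4}$$
It suffices to impose them for $b,d$ with coefficients in $\mathbb Q(i)$. They are therefore countably many linear constraints, which can be added successively to the semidefinite programs. Let $Q^+_{\rm inf}$ be the set of correlations passing all levels with (4) added.

**Theorem A.** *For every linear network,*
$$Q_{\rm inf}=Q_{\rm fer}\qquad\text{and}\qquad Q^+_{\rm inf}=Q.$$
*In particular, $Q$ is compact and has a complete outer semidefinite hierarchy.*

An *induced minor* of a graph is obtained by deleting vertices and contracting edges.

**Theorem B.** *For the network of a graph $G$, the following are equivalent.*

1. *$Q_{\rm inf}=Q$ for all input and output sets.*
2. *Neither $K_4$ nor $K_{2,3}$ is an induced minor of $G$.*
3. *$G$ can be built from vertices, edges and cycles by disjoint unions and by gluing along a vertex or an edge.*

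*In particular, quantum inflation is complete for the triangle, for all cycles and for all outerplanar graphs. It is incomplete for $K_4$, already with binary outputs and at most five inputs per party.*

For a real polynomial $f$ in the entries of $p$, define $\hat f\in\mathcal A$ by replacing each monomial $\prod_kp(\mathbf a^k|\mathbf x^k)$ with $\prod_kE^{(k)}_{\mathbf a^k|\mathbf x^k}$.

**Theorem C.** *For a linear network, $f\ge0$ on $Q_{\rm fer}$ if and only if, for every $\varepsilon>0$,*
$$\hat f+\varepsilon=\sum_jg_j^*g_j+\sum_j\big(h_j-\pi_j(h_j)\big)$$
*for finitely many $g_j,h_j\in\mathcal A$ and $\pi_j\in\mathfrak S$. For the triangle, these certificates therefore characterize the polynomial inequalities valid on $Q$.*

I make no claim about the limit of the hierarchy when two parties share several sources.

### 1.4 Method

Klep and Schweighofer [KS, Theorem 3.12] showed that sums of hermitian squares modulo commutators certify trace positivity on finite von Neumann algebras. They separate a polynomial from the cone of certificates, pass to an extreme state, and build an operator model by the GNS construction. We follow this scheme, with permutation invariance in place of cyclic invariance.

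The new difficulty is that the GNS space has no tensor factors corresponding to the sources. We therefore apply the GNS construction to circuits and obtain a tensor category (§3). We show that the measurements can be compressed to its dualizable part without changing their commutation relations or their correlation (§4). The Doplicher–Roberts theorem then supplies the source spaces, which are in general graded (§5). Sections 6 and 7 decide when the grading can be removed.

All networks below are linear.

## 2. Invariant states

Let $\Sigma$ be the set of $\mathfrak S$-invariant states on $\mathcal A$, and let $\Sigma^+$ consist of those satisfying (4). Put $p_\omega(\mathbf a|\mathbf x)=\omega(E^{(1)}_{\mathbf a|\mathbf x})$. Call $\omega$ *multiplicative* if $\omega(bd)=\omega(b)\omega(d)$ whenever $b,d$ are supported in disjoint sets.

**Lemma 2.1.**

(a) *$Q$ is the set of correlations of fermionic models in which all $K_s$ are purely even.*

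(b) *In quantum and fermionic models, the POVMs may be taken projective.*

(c) *Every $p\in Q_{\rm fer}$ equals $p_\omega$ for a multiplicative $\omega\in\Sigma$. If $p\in Q$, one can take $\omega\in\Sigma^+$.*

*Proof.* (a) One inclusion is clear. The other is the argument of Bravyi and Vyalyi [BV]. A *slice at $s$* of an operator is the operator on $K_s$ obtained by taking a matrix element in all other factors.

If $v\ne w$ share $s$, they share no other source. Taking matrix elements in $[E^v,E^w]=0$ therefore shows that the slices of $E^w$ at $s$ commute with $E^v$, and hence with its slices. Let $M_{s,v}$ be generated by the slices at $s$ of the operators of $v$. Each $E^v$ commutes with all the $M_{s,v}'$, so it lies in $\overline\bigotimes_sM_{s,v}$ by the commutation theorem.

(b) Suppose $v$ has outputs $1,\dots,m$. Add a purely even factor $\mathbb C^{m+1}$, in the state $|0\rangle$, to one source of $v$. The column $J=(E_{a|x}^{1/2})_a$ is an isometry, so
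$$U=\begin{pmatrix}0&J^*\\ J&1-JJ^*\end{pmatrix}$$
is a self-adjoint unitary. Use the projections $U|a\rangle\langle a|U$, merging the outcome $0$ with the outcome $1$. They compress to $E_{a|x}$ on $|0\rangle$ and commute with the operators of the other parties.

(c) Take a projective model and $n$ copies of each source. Let $E^{v,i}_{a|x}$ act on the copies specified by $i$. Operators with disjoint supports commute because they are even. If operators of different parties overlap, then by linearity they involve only one copy of each source, so they commute as in the original model.

The product vectors define invariant multiplicative states, compatible as $n$ varies. In the purely even case, the left side of (4) is $\operatorname{Tr}(\rho\rho')\ge0$, where $\rho,\rho'$ are the reduced density operators of $b\Omega,d\Omega$ at the two transposed sites. ∎

For every word $m$ in the generators, $1-m^*m$ is a sum of hermitian squares, by telescoping. For $|\lambda|=1$,
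$$2-\lambda m-\bar\lambda m^*=(1-\lambda m)^*(1-\lambda m)+(1-m^*m).$$
Consequently,
$$\text{for each }h=h^*,\text{ both }C\pm h\text{ are sums of hermitian squares for large }C.\tag{5}$$
Also $|\omega(m)|\le1$ for every state, so $\Sigma$ and $\Sigma^+$ are compact convex sets under pointwise convergence.

**Lemma 2.2.** *The extreme points of $\Sigma$ and of $\Sigma^+$ are multiplicative.*

*Proof.* We adapt Størmer's argument [St]. Define $\omega_h(d)=\omega(h'd)$, where $h'$ is a translate of $h$ supported away from $d$. By invariance, this is well defined, bilinear, and invariant in $d$.

We have $\omega_{g^*g}(d)=\omega(g'^*dg')$, so $\omega_{g^*g}$ is positive. It satisfies (4) if $\omega$ does, as one sees by replacing $b$ with $g'b$.

For $h=h^*$, it follows from (5) that $2C\omega=\omega_{C+h}+\omega_{C-h}$ is a decomposition within the cone over $\Sigma$, respectively $\Sigma^+$. If $\omega$ is extreme, $\omega_h$ is therefore a multiple of $\omega$. Evaluating at $1$ gives $\omega_h=\omega(h)\omega$. ∎

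The following theorem is proved in §§3–5.

**Theorem 2.3 (Reconstruction).** *If $\omega\in\Sigma$ is multiplicative, then $p_\omega\in Q_{\rm fer}$. If also $\omega\in\Sigma^+$, then $p_\omega\in Q$.*

*Proof of Theorem A.* Lemma 2.1(c) gives $Q_{\rm fer}\subseteq Q_{\rm inf}$ and $Q\subseteq Q^+_{\rm inf}$.

Let $p\in Q_{\rm inf}$. A pointwise cluster point of the level-$n$ states is an element of $\Sigma$ satisfying (2) for all $n$. Put $z_k=E^{(k)}_{\mathbf a|\mathbf x}-p(\mathbf a|\mathbf x)$. Every $\omega\in\Sigma$ satisfies
$$\omega(z_1z_2)=\lim_{N\to\infty}\omega\Big(\Big(\frac1N\sum_{k\le N}z_k\Big)^2\Big)\ge\omega(z_1)^2\ge0.$$
Hence the states with $\omega(z_1z_2)=0$ for all $\mathbf a,\mathbf x$ form a closed face of $\Sigma$. This face is nonempty by (2), and $p_\omega=p$ on it. By Krein–Milman it contains an extreme point of $\Sigma$. Lemma 2.2 and Theorem 2.3 give $p\in Q_{\rm fer}$.

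The same argument with $\Sigma^+$ gives $Q^+_{\rm inf}\subseteq Q$. Finally, $Q$ is the image of the compact set of multiplicative states in $\Sigma^+$. ∎

*Proof of Theorem C.* A multiplicative $\omega\in\Sigma$ satisfies $\omega(\hat f)=f(p_\omega)$. Thus the certificates imply $f\ge0$ on $Q_{\rm fer}$, by Lemma 2.1(c).

Conversely, suppose $\hat f+\varepsilon$ has no certificate. By (5), $1$ is an algebraic interior point of the cone of self-adjoint elements having a certificate. As in [KS], Eidelheit–Kakutani separation gives $\omega\in\Sigma$ with $\omega(\hat f)\le-\varepsilon$. We may take $\omega$ extreme. Then $p_\omega\in Q_{\rm fer}$ and $f(p_\omega)<0$. ∎

## 3. A GNS construction for circuits

We use string diagrams for symmetric tensor categories. Two acyclic diagrams with the same boxes and the same connections represent the same morphism [JS]. The symmetry is denoted by $\tau$. We often suppress identity factors and permutations of tensor factors.

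**Proposition 3.1.** *Let $\omega\in\Sigma$ be multiplicative. There is a symmetric tensor $C^*$-category $\mathcal C$, with finite direct sums, subobjects and $\operatorname{End}(\mathbf 1)=\mathbb C$, that has the following properties.*

(i) *Its morphism spaces are $\sigma$-weakly closed spaces of operators, and tensoring with an identity is normal.*

(ii) *It contains objects $s\in S$, isometries $\Omega_s:\mathbf 1\to s$, and projective measurements $(E^v_{a|x})_a$ on $\bigotimes_{s\in S_v}s$. Measurements of different parties commute on $\bigotimes_{s\in S}s$.*

(iii) *$\Omega^*\big(\prod_vE^v_{a_v|x_v}\big)\Omega=p_\omega(\mathbf a|\mathbf x)$, where $\Omega=\bigotimes_s\Omega_s$.*

(iv) *If $\omega\in\Sigma^+$, then for all $\xi:\mathbf 1\to s\otimes Y$ and $\eta:\mathbf 1\to s\otimes Y'$,*
$$N(\xi,\eta):=(\xi\otimes\eta)^*\,\tau\,(\xi\otimes\eta)\ge0,$$
*where $\tau$ exchanges the two factors $s$.*

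*Proof.* **Circuits.** Take the free strict symmetric monoidal category whose objects are words in $S$ and whose generating morphisms are the symbols
$$\Omega_s:\mathbf 1\to s,\qquad \Omega_s^*:s\to\mathbf 1,\qquad E^v_{a|x}:\bigotimes_{s\in S_v}s\to\bigotimes_{s\in S_v}s.$$
Call its morphisms *circuits* and the symbols $E^v_{a|x}$ *gates*. Let $\mathcal F$ be its linearization. Reflection of diagrams, fixing each gate, defines an antilinear involution.

Continue each wire through each gate to the output wire with the same source. This divides the wires into *strands*. In a closed circuit $c:\mathbf 1\to\mathbf 1$, every strand runs from some $\Omega_s$ to some $\Omega_s^*$. Assign distinct sites, of the appropriate sources, to the strands. The gates then become generators of $\mathcal A$. Multiply them in an order compatible with the circuit, and let $[c]$ be the value of $\omega$ on the product.

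Gates that are incomparable in the circuit have disjoint supports, so the order does not matter. By invariance, neither does the assignment of sites. We have $[c^*]=\overline{[c]}$, and multiplicativity gives $[c\otimes c']=[c][c']$.

**Positivity.** Let $\xi\in\mathcal F(\mathbf 1,X)$. Assign fixed sites to the output strands. Assign sites to the other strands in infinitely many mutually disjoint ways. This gives elements $b_1,b_2,\ldots\in\mathcal A$ with $\omega(b_j^*b_k)=[\xi^*\xi]$ for $j\ne k$. With $\bar b_n=\frac1n\sum_{k\le n}b_k$, we obtain
$$[\xi^*\xi]=\lim_n\omega(\bar b_n^*\bar b_n)\ge0.\tag{6}$$
Let $H(X)$ be the separated completion of $\mathcal F(\mathbf 1,X)$ for the form $[\xi^*\eta]$.

**Representation.** A morphism $f\in\mathcal F(X,Y)$ acts, for every word $W$, by
$$f_W:\xi\mapsto(f\otimes1_W)\xi,\qquad \xi\in\mathcal F(\mathbf 1,XW).$$
Its formal adjoint is $(f^*)_W$. Permutations and the $\Omega_s$ act isometrically. The relations of $\mathcal A$ hold inside every closed circuit. So the gates act as projective measurements, and gates of different parties commute. It follows that every circuit acts by contractions, and every $f$ defines a bounded block-diagonal operator
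$$\bigoplus_WH(XW)\to\bigoplus_WH(YW).$$
Let $\mathcal C(X,Y)$ be the $\sigma$-weak closure of these operators.

For $f\in\mathcal C(X,Y)$, put $(f\otimes1_Z)_W=f_{ZW}$. Define $1_Z\otimes f$ by conjugating with the symmetry. Both operations are normal and extend those of $\mathcal F$. The axioms of a symmetric tensor $*$-category are separately $\sigma$-weakly continuous in each morphism, so they pass to $\mathcal C$. By multiplicativity, a closed circuit $c$ acts as the scalar $[c]$. Thus $\operatorname{End}(\mathbf 1)=\mathbb C$.

Adjoin finite direct sums and subobjects in the usual way. We write $(X,e)$ for the subobject given by a projection $e\in\operatorname{End}(X)$. Properties (i)–(iii) hold by construction.

**Swap inequalities.** First let $\xi,\eta$ belong to $\mathcal F$. Form averages $\bar b_n,\bar d_n$ for them as in (6), on disjoint sets of sites. Then
$$N(\xi,\eta)=\lim_n\omega\big((\bar b_n\bar d_n)^*\tau(\bar b_n\bar d_n)\big)\ge0,$$
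because all but a fraction $O(1/n)$ of the terms equal $N(\xi,\eta)$.

For a word $X$, the space $\mathcal C(\mathbf 1,X)$ is a Hilbert space with inner product $\xi^*\eta$. The image of $\mathcal F(\mathbf 1,X)$ is weakly dense in it, hence norm dense. So (iv) holds whenever $Y,Y'$ are words. The general case follows by summing over the components of direct sums. ∎

## 4. Compression to the dualizable part

An object $D$ is *dualizable* if there are an object $\bar D$ and morphisms $\mathbf 1\to D\otimes\bar D$ and $\bar D\otimes D\to\mathbf 1$ satisfying the two zigzag identities. We use the following standard facts [NT, §2.2].

- Dualizable objects are closed under duals, tensor products, finite direct sums and subobjects.
- Morphism spaces between dualizable objects are finite-dimensional.
- There are natural bijections $\mathcal C(X\otimes D,Y)\cong\mathcal C(X,Y\otimes\bar D)$. We call this *bending* the wire $D$.

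Call a projection $e\in\operatorname{End}(X)$ dualizable if $(X,e)$ is. Let $P_X$ be the supremum of the dualizable projections on $X$.

**Lemma 4.1.** *The dualizable projections on $X$ form an upward directed set. Every $f:X\to Y$ satisfies $fP_X=P_Yf$. If $D$ is dualizable, then $P_{X\otimes D}=P_X\otimes1_D$.*

*Proof.* By polar decomposition, the range projection of a morphism with dualizable domain is dualizable. Applying this to $(X,e)\oplus(X,e')\to X$ shows that $e\vee e'$ is dualizable whenever $e$ and $e'$ are. Applying it to $fe$ gives $fP_X=P_YfP_X$. The same identity for $f^*$ then gives $fP_X=P_Yf$.

By normality, $P_{X\otimes D}\ge P_X\otimes1$. Conversely, let $f:U\to X\otimes D$ have dualizable domain. Bending gives a morphism $U\otimes\bar D\to X$, which is fixed by $P_X$. Hence $(P_X\otimes1)f=f$. ∎

For $\xi:\mathbf 1\to X\otimes Y$, put $\xi^\flat=\xi^*\tau_{Y,X}:Y\otimes X\to\mathbf 1$ and
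$$\rho_\xi=(1_X\otimes\xi^\flat)(\xi\otimes1_X)\in\operatorname{End}(X),\qquad
\sigma_\xi=(\xi^\flat\otimes1_Y)(1_Y\otimes\xi)\in\operatorname{End}(Y).$$
For ordinary Hilbert spaces these are the reduced density operators of $\xi$. In $\mathcal C$ they may vanish even when $\xi\ne0$. They are self-adjoint, since reflection preserves the connections in their diagrams.

The next lemma is in the spirit of the statistics parameter of [DHR] and of Okounkov's proof of Thoma's theorem [Ok].

**Lemma 4.2.** *We have $P_Y\sigma_\xi=\sigma_\xi$. If $\sigma_\xi=0$, then $\rho_\xi=0$.*

*Proof.* Write $\rho=\rho_\xi$ and $\sigma=\sigma_\xi$. Both $(\rho\otimes1)\xi$ and $(1\otimes\sigma)\xi$ equal $(1\otimes\xi^\flat\otimes1)(\xi\otimes\xi)$. By functional calculus and normality,
$$(h(\rho)\otimes1)\xi=(1\otimes h(\sigma))\xi\tag{7}$$
for every Borel function $h$ bounded on the spectra. If $\sigma=0$, then $(\rho\otimes1)\xi=0$. This gives $\rho^2=0$, so $\rho=0$.

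Let $\chi$ be the indicator of $\{|t|\ge\delta\}$, where $\delta>0$. Put $h(t)=\chi(t)/t$, with $h(0)=0$. Set
$$e=\chi(\rho),\qquad e'=\chi(\sigma),\qquad \alpha=(e\otimes e')\xi,\qquad \beta=\xi^\flat(e'\otimes h(\rho)).$$
By (7),
$$(e\otimes\beta)(\alpha\otimes e)=e\rho h(\rho)=e,\qquad
(\beta\otimes e')(e'\otimes\alpha)=h(\sigma)\sigma e'=e'.$$
So $(X,e)$ and $(Y,e')$ are dual to each other, and $e'\le P_Y$. Now let $\delta\to0$. ∎

**Lemma 4.3.** *Let $U,W$ be dualizable, let $f:U\to X\otimes Y$ and $g:Z\otimes X\to W$, and put $t=(g\otimes1_Y)(1_Z\otimes f)$. Then $(1_W\otimes P_Y)t=t$.*

*Proof.* Bend $U$ into $Y$ and $W$ into $Z$. Since $P_{Y\otimes\bar U}=P_Y\otimes1$, this reduces the claim to the case $U=W=\mathbf 1$.

Put $\xi=(1\otimes(1-P_Y))f$. Then $\sigma_\xi=(1-P_Y)\sigma_\xi$, so Lemma 4.2 gives $\sigma_\xi=0$ and $\rho_\xi=0$. The morphism $t'=(1-P_Y)t=(g\otimes1)(1\otimes\xi)$ satisfies
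$$t'^*t'=(g\otimes1_Z)(1_Z\otimes\rho_\xi\otimes1_Z)(1_Z\otimes\tau_{Z,X}g^*).$$
Indeed, both diagrams join $\xi$ to $g$ along $X$, join $\xi$ to $\xi^*$ along $Y$, and join $g^*$ to $\xi^*$ along $X$. Hence $t'=0$. ∎

The next lemma handles cycles in the network. In it, $E$ will be the measurement of one party, and $R_i$ will collect the measurements of other parties that receive its $i$-th source.

**Lemma 4.4.** *Let $X=X_1\otimes\dots\otimes X_m$. Let*
$$E\in\operatorname{End}(X),\qquad R_0\in\operatorname{End}(Y),\qquad R_i\in\operatorname{End}(X_i\otimes Y)\quad(1\le i\le m)$$
*be self-adjoint and mutually commuting on $X\otimes Y$. Put $R=R_0R_1\cdots R_m$ and $P=\bigotimes_iP_{X_i}$. Let $e_i$ and $e'$ be dualizable projections on $X_i$ and $Y$, and put $e=\bigotimes_ie_i$. Then*
$$(e\otimes e')\,E\,(1-P)\,R\,(e\otimes e')=0.$$

*Proof.* Put $D_i=(X_i,e_i)$, $D=\bigotimes_iD_i$ and $W=(Y,e')$. Define
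$$h_i=(1\otimes e')R_i(e_i\otimes1):D_i\otimes Y\to X_i\otimes W.$$
Bend $W$ to obtain $k_i:D_i\otimes Y\otimes\bar W\to X_i$. Let $r_i$ be the range projection of $k_i$, and put $r=\bigotimes_ir_i$. Then $(r_i\otimes1_W)h_i=h_i$.

*Step 1: the morphism $y=(1\otimes e')R(e\otimes e')$ satisfies $ry=y$.* Fix $i$ and move $R_i$ to the left end of the product $R$. None of the other factors acts on $X_i$, so they commute with $e_i$. Thus $y$ has $h_i$ as its leftmost factor, and $r_iy=y$.

*Step 2: $r(1-P)Ee=0$.* Take $m$ copies $Y_1,\dots,Y_m$ of $Y$, and let $R_i$ act on $X_i\otimes Y_i$. The $R_i$ now act on disjoint factors, and each still commutes with $E$. Consider
$$T=\Big(\bigotimes_ih_i^*\Big)(Ee\otimes1):D\otimes W^{\otimes m}\to D\otimes Y_1\otimes\dots\otimes Y_m.$$
Moving $E$ past the $R_i$ gives
$$T=(eE\otimes1)\Big(\bigotimes_if_i\Big),\qquad f_i=R_i(e_i\otimes e'):D_i\otimes W\to X_i\otimes Y_i.$$
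For fixed $i$, we may apply all $f_j$ with $j\ne i$ first. Lemma 4.3, with $f=f_i$ and $g=eE$, then gives $P_{Y_i}T=T$.

By Lemma 4.1, $(1_{D_i}\otimes P_Y)h_i^*=h_i^*(P_{X_i}\otimes1_W)$. Using this for every $i$ in the first formula for $T$, we find
$$\Big(\bigotimes_ih_i^*\Big)\big((1-P)Ee\otimes1\big)=0.$$
Bending the wires $W$ gives $(\bigotimes_ik_i^*)(1-P)Ee=0$. The operators $k_ik_i^*$, placed on $X$, are commuting positive operators with supports $r_i$. Their product therefore has support $r$. This proves Step 2.

Step 1 and the adjoint of Step 2 give $eE(1-P)y=eE(1-P)ry=0$. ∎

## 5. Proof of the reconstruction theorem

We use the following form of the Doplicher–Roberts theorem ([DR, §7]; see also [Mü]).

> Let $\mathcal D$ be a small symmetric tensor $C^*$-category with direct sums, subobjects and $\operatorname{End}(\mathbf 1)=\mathbb C$, in which every object is dualizable. Then there are a compact group and a central element $\kappa$ with $\kappa^2=1$ such that $\mathcal D$ is unitarily equivalent, as a symmetric tensor $*$-category, to the category of finite-dimensional unitary representations of that group, graded by $\kappa$ and equipped with the symmetry (3).

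Apply this to the dualizable objects of $\mathcal C$, and let $\Phi$ be the equivalence.

**The source spaces.** The finite-dimensional super Hilbert spaces $\Phi(s,e)$, for dualizable $e\ge\Omega_s\Omega_s^*$, form a directed system with even isometries. Let $K_s$ be the completion of their union. The morphism $\Omega_s$ gives an even unit vector in $K_s$, which we also call $\Omega_s$.

Let $X$ be a tensor product of distinct sources, and let $K_X$ be the corresponding product of the $K_s$. For a product $e=\bigotimes_se_s$ of such dualizable projections, identify $\Phi(X,e)$ with $\bigotimes_s\Phi(s,e_s)\subseteq K_X$. Let $\Pi_e$ be the projection onto this subspace. Then $\Pi_e\uparrow1$.

For $f\in\operatorname{End}(X)$, the operators $\Phi(efe)$ are compatible under compression and have norm at most $\|f\|$. So there is a unique even operator $\Psi(f)$ on $K_X$ with
$$\Pi_e\Psi(f)\Pi_e=\Phi(efe)\quad\text{for all }e.$$
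The map $\Psi$ is linear, positive and unital. It commutes with tensoring by identities and with permutations of factors, because $\Phi$ does. Moreover $\langle\Omega,\Psi(f)\Omega\rangle=\Omega^*f\Omega$.

Now take $X=\bigotimes_{s\in S}s$ and $\mathbf P=\bigotimes_sP_s$. We claim that
$$\Psi(f\mathbf Pg)=\Psi(f)\Psi(g).\tag{8}$$
For product projections $\tilde e\ge e$, functoriality gives
$$\Phi(ef\tilde ege)=\Pi_e\Psi(f)\Pi_{\tilde e}\Psi(g)\Pi_e.$$
Let $\tilde e\uparrow\mathbf P$. The left side converges to $\Phi(ef\mathbf Pge)$, since $\operatorname{End}(X,e)$ is finite-dimensional. This proves (8).

**The measurements.** Choose one projection $E^v=E^v_{a_v|x_v}$ for each party. Fix $v$, and let $R=\prod_{w\in T}E^w$ with $T\subseteq V\setminus\{v\}$. Let $X_1,\dots,X_m$ be the sources of $v$, and let $Y$ be the product of the remaining sources.

By linearity, each $w\in T$ receives at most one of the $X_i$. Grouping the factors of $R$ accordingly puts us in the setting of Lemma 4.4. Since $E^v$ does not act on $Y$, that lemma gives $eE^vRe=eE^v\mathbf PRe$ for all product projections $e$. By (8),
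$$\Psi(E^vR)=\Psi(E^v)\Psi(R).$$
Taking $T=\{w\}$ shows that $\Psi(E^v)$ and $\Psi(E^w)$ commute. Induction gives $\prod_v\Psi(E^v)=\Psi(\prod_vE^v)$. Thus the POVMs $\Psi(E^v_{a|x})$ form a fermionic model, and its correlation is $p_\omega$ by Proposition 3.1(iii).

**The even case.** Let $\omega\in\Sigma^+$, and suppose some $\Phi(s,e)$ has a nonzero odd part. That part is a subrepresentation, so it corresponds to a nonzero dualizable subobject $D$ of $s$.

Let $\xi:\mathbf 1\to D\otimes\bar D$ be the coevaluation. Then $\Phi(\xi)$ is a nonzero vector in a product of two purely odd spaces. On a product of purely odd spaces, a transposition acts as minus the ordinary transposition. Hence $N(\xi,\xi)=-\operatorname{Tr}(\varrho^2)<0$, where $\varrho$ is the ordinary reduced density matrix of $\Phi(\xi)$. This contradicts Proposition 3.1(iv).

So all $K_s$ are purely even, and $p_\omega\in Q$ by Lemma 2.1(a). This proves Theorem 2.3, and with it Theorems A and C. ∎

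## 6. Removing the fermions

### 6.1 The triangle

Let $\Gamma_s$ be the grading operator of $K_s$. In a fermionic model of the triangle, let the effects $A,B,C$ act on the factors $12$, $23$, $13$. Then $A$ and $B$ are placed as ordinary operators. Write $C=C_0+C_1$, where $C_j$ has parity $j$ in each of its two factors. Its placement is $\tilde C=C_0+\Gamma_2C_1$.

Replace $\tilde C$ by $C'=C_0+\Gamma_1\Gamma_3C_1$, which is an ordinary operator on $K_1\otimes K_3$. On the even part of the total space, $C'=\tilde C$. On the odd part, $C'=\Gamma_1\tilde C\Gamma_1=\Gamma_3\tilde C\Gamma_3$. So the operators $C'$ form POVMs that commute with $A$ and $B$. The correlation is unchanged because $\Omega$ is even.

By Lemma 2.1(a) and Theorem A, **$Q_{\rm inf}=Q$ for the triangle.**

### 6.2 A general criterion

Consider cycles in the party–source incidence graph. The *corner* of a cycle at a party $v$ is the two-element set of sources next to $v$ on the cycle. We use the following condition.

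**(R)** There is a family $\mathcal P$ of cycles spanning the binary cycle space such that, for each party $v$, the corners at $v$ of the members of $\mathcal P$ are pairwise distinct and are the edges of a forest on $S_v$.

Tree networks satisfy (R) with $\mathcal P=\emptyset$. So the next proposition also recovers the completeness of inflation for trees [XKR]. Its proof uses loop operators as in the Bravyi–Kitaev encoding [BK], but we need a joint eigenvector that is a product over the sources.

**Proposition 6.1.** *If (R) holds, then $Q_{\rm fer}=Q$.*

*Proof.* Fix a fermionic model and order the sources.

**Separating the signs.** Let $\gamma_s$, $s\in S$, be anticommuting self-adjoint unitaries in a faithful finite-dimensional representation of the Clifford algebra. For $\mu\subseteq S$, let $\gamma_\mu$ be the ordered product. Let $\mathrm{Cl}_v$ be the span of the $\gamma_\mu$ with $\mu\subseteq S_v$ of even size.

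Let $\Lambda_\mu$ be the projection of $\bigotimes_sK_s$ onto the vectors that are odd exactly in the factors $s\in\mu$. Put $U=\sum_\mu\Lambda_\mu\otimes\gamma_\mu$. This unitary fixes $\Omega\otimes\theta$ for every $\theta$.

For homogeneous $y\in B(K_s)$, put $j_s(y)=(\prod_{s'<s}\Gamma_{s'})^{|y|}\,y$. The Clifford relations give
$$U(j_s(y)\otimes1)U^*=y\otimes\gamma_s^{|y|}.$$
A placed effect $E^v$ is a weak limit of linear combinations of even products of the $j_s(y)$ with $s\in S_v$. Therefore
$$U(E^v\otimes1)U^*=\sum_{\mu\subseteq S_v,\ |\mu|\text{ even}}E^v_\mu\otimes\gamma_\mu,\tag{9}$$
where $E^v_\mu$ is an ordinary operator on $\bigotimes_{s\in S_v}K_s$ that is odd exactly in the factors $s\in\mu$.

For $v\ne w$, even sets $\mu\subseteq S_v$ and $\nu\subseteq S_w$ are determined by $\mu\triangle\nu$, by linearity. Comparing coefficients in the commutator of the sums (9) gives
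$$[E^v_\mu\otimes\gamma_\mu,\ E^w_\nu\otimes\gamma_\nu]=0.\tag{10}$$

**Realizing the signs locally.** Extend the forest at $v$ to a spanning tree $T_v$ on $S_v$. Let $T$ be the union of the edge sets of these trees; it is a disjoint union by linearity. Let $\mathcal B$ be the $*$-algebra generated by self-adjoint unitaries $\beta_t$, $t\in T$, subject to
$$\beta_t\beta_{t'}=(-1)^{|t\cap t'|}\beta_{t'}\beta_t.$$
For each source $s$, choose a finite-dimensional space $L_s$ carrying anticommuting self-adjoint unitaries $g_{s,t}$, indexed by the $t\in T$ containing $s$. For $t=\{s<s'\}$, the formulas
$$\lambda(\beta_t)=i\gamma_s\gamma_{s'},\qquad \pi(\beta_t)=g_{s,t}\otimes g_{s',t}$$
define two representations of $\mathcal B$. The second acts on the ordinary tensor product $\bigotimes_sL_s$.

Every even subset of $S_v$ is the mod 2 sum of a unique set of edges of $T_v$. So $\lambda$ maps the subalgebra generated by $\{\beta_t:t\in T_v\}$ isomorphically onto $\mathrm{Cl}_v$. Let $m_{v,\mu}$ be the preimage of $\gamma_\mu$. It is a scalar multiple of a monomial.

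For $C\in\mathcal P$, let $\ell_C$ be the product of the $\beta_t$ over the corners of $C$. Then $\lambda(\ell_C)$ is a scalar. Up to sign, $\pi(\ell_C)$ is the product of the operators $g_{s,t}g_{s,t'}$ over the sources $s$ on $C$, where $t,t'$ are the corners of $C$ containing $s$.

Different members of $\mathcal P$ use disjoint pairs of generators in $L_s$. These products therefore commute, and we choose a joint unit eigenvector $\Theta_s$. Put $\Theta=\bigotimes_s\Theta_s$. Since $\ell_C^2$ is a scalar, $\pi(\ell_C)\Theta=\pm\lambda(\ell_C)\Theta$. Applying one $g_{s,t}$, with $t$ a corner of $C$, changes this sign and no other. So we can arrange that
$$\pi(\ell_C)\Theta=\lambda(\ell_C)\Theta\qquad(C\in\mathcal P).\tag{11}$$

**The quantum model.** Use the spaces $K_s\otimes L_s$, the vectors $\Omega_s\otimes\Theta_s$, and the effects
$$F^v=\sum_\mu E^v_\mu\otimes\pi(m_{v,\mu}).$$
These are images of (9) under a unital $*$-homomorphism, so they form POVMs. They act only on the sources of $v$. Monomials of $\mathcal B$ commute up to the same signs in $\pi$ and in $\lambda$, so (10) shows that different parties commute.

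Expand the correlation as a sum over families $(\mu_v)_v$. Since each $\Omega_s$ is even, a term vanishes unless every source lies in an even number of the $\mu_v$. In that case $\{(v,s):s\in\mu_v\}$ belongs to the cycle space, so $\prod_vm_{v,\mu_v}$ is a scalar multiple of a product of the $\ell_C$. By (11), its expectation in $\Theta$ equals the scalar $\prod_v\gamma_{\mu_v}$. Hence the $F^v$ give the same correlation as (9). Lemma 2.1(a) finishes the proof. ∎

*Proof of (3)⇒(1) in Theorem B.* Vertices, edges and cycles satisfy (R). When two graphs are glued along at most one vertex or one edge, their cycle spaces together span the new cycle space. At a common vertex, the two forests have at most one node in common, so their union is a forest. Thus (R) is preserved. Apply Proposition 6.1 and Theorem A. ∎

*Proof of (2)⇒(3).* The graphs in (3) are the ring graphs of [GRV]; we give a direct argument. Induct on the number of vertices. We may assume that $G$ is 2-connected and is not a cycle. Let $C$ be a shortest cycle, which is induced, and let $D$ be a component of $G-C$. Then $D$ has at least two neighbours on $C$.

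If it has three or more, we obtain $K_4$ as an induced minor. If it has exactly two and they are nonadjacent, we obtain $K_{2,3}$ by contracting $D$ and the interiors of the two arcs of $C$. So it has exactly two neighbours, and they are adjacent. Then $G$ is obtained by gluing two smaller induced subgraphs along this edge. ∎

## 7. Counterexamples

We first need a rigidity lemma for ordinary Hilbert spaces. Related rigidity results in the tensor-product model appear in [SBB].

**Lemma 7.1.** *Let $A,B,C$ be commuting self-adjoint unitaries on $K_1\otimes K_2\otimes K_3$, acting on the factors $12$, $23$, $13$. Let $\Omega$ be a product unit vector with $ABC\Omega=\pm\Omega$. Then $A\Omega$ is a product vector.*

*Proof.* Absorb the sign into $C$. Take three copies of $K_2$. Let $A_j,B_j$ use the $j$-th copy, and let $\Omega$ now denote the product vector on all five factors. Every $A_j$ commutes with every $B_k$, all of them commute with $C$, and $A_j\Omega=B_jC\Omega$. So for $j\ne k$,
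$$A_kA_j\Omega=B_jCA_k\Omega=B_jB_k\Omega.$$
The left side has $\Omega_3$ as a tensor factor and the right side has $\Omega_1$. Hence this vector is a unit vector $\zeta_{jk}$ on the copies $j,k$, tensored with the original vectors on all other factors.

Put $\alpha=A(\Omega_1\otimes\Omega_2)$, and consider the identity
$$A_3(A_2A_1\Omega)=B_1C(A_3A_2\Omega).$$
The left side is $\alpha$ on $K_1$ and copy 3, tensored with $\zeta_{12}\otimes\Omega_3$. The right side is $\alpha$ on $K_1$ and copy 1, tensored with $\zeta_{23}\otimes\Omega_3$. So the reduced state on $K_1$ and copy 3 is both the pure state $\alpha$ and a product state. ∎

*Proof of (1)⇒(2) in Theorem B.* Suppose $H\in\{K_4,K_{2,3}\}$ is an induced minor of $G$. We construct $p\in Q_{\rm fer}\setminus Q$.

There are disjoint connected vertex sets $V_h$, $h\in H$, such that $V_h$ and $V_k$ are joined by an edge exactly when $hk$ is an edge of $H$. Choose one such edge for each $hk$, and join their endpoints inside each $V_h$ by a minimal tree. Since $H$ has maximum degree three, the result is a subdivision $H'\subseteq G$ of $H$.

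Let $0$ be a vertex of degree three in $H$, with neighbours $1,2,3$. Let $u\in V_0$ be the corresponding vertex of degree three in $H'$.

**The correlation.** To each edge $s=vw$ of $H'$, assign $K_s=\mathbb C^2$, graded by the Pauli matrix $Z$, with $\Omega_s$ the even basis vector. Let $\gamma_{s,v}=j_s(X)$ and $\gamma_{s,w}=j_s(Y)$, where $X,Y$ are the other Pauli matrices and $j_s$ is as in §6.2. These self-adjoint unitaries all anticommute, and $\Omega$ is an eigenvector of each $\gamma_{s,v}\gamma_{s,w}$. All other sources and parties are trivial.

For each pair of edges $s<s'$ of $H'$ at $v$, give $v$ an input that measures the $\pm1$-valued observable $i\gamma_{s,v}\gamma_{s',v}$. Observables of different parties commute. Let $B_j$, for $j=2,3$, be the observable at $u$ for the edges leading towards $V_1$ and $V_j$. These two anticommute. Give $u$ two further inputs, measuring $B_\pm=(B_2\pm B_3)/\sqrt2$. This defines $p\in Q_{\rm fer}$.

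For each cycle of $H'$, the product of the observables along it is a multiple of $\prod_s\gamma_{s,v}\gamma_{s,w}$, taken over its edges. Hence:
$$\text{the product of the observables along each cycle has expectation }\pm1.\tag{12}$$
For $j=2,3$, choose a cycle using $B_j$. Let $R_j$ be the product of its other observables, with the sign chosen so that $B_j\Omega=R_j\Omega$. Then
$$\langle B_jR_j\rangle=1,\qquad \langle B_\pm(R_2\pm R_3)\rangle=\sqrt2.\tag{13}$$

**Consequences for a quantum model.** Suppose $p$ has a quantum model, which we take projective. From now on the symbols refer to its observables. Conditions (12) and (13) depend only on $p$, so they still hold.

We use the usual CHSH argument. The squared norms of $(R_2\pm R_3)\Omega$ sum to $4$, and each is at least $2$ by (13). Equality in Cauchy–Schwarz gives $(R_2+R_3)\Omega=\sqrt2B_+\Omega$. Thus $(R_2+R_3)^2\Omega=2\Omega$. Since $B_j\Omega=R_j\Omega$, it follows that
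$$(B_2B_3+B_3B_2)\Omega=(R_3R_2+R_2R_3)\Omega=0.$$

Now merge each $V_h$ into one party. For an edge $hk$ of $H$, let $K_{hk}$ be the tensor product of the sources between $V_h$ and $V_k$. Absorb every other source touching $V_h$ into one of the spaces $K_{hk}$, and discard the remaining sources. Because the minor is induced, the operators of $h$ act only on the spaces of the edges at $h$.

For distinct neighbours $k,l$ of $h$, let $O_{h;kl}$ be the product of the observables along the path of $H'$ in $V_h$ linking the edges to $V_k$ and $V_l$. These are self-adjoint unitaries, and they commute for different $h$. By (12), their product along any cycle of $H$ sends $\Omega$ to $\pm\Omega$. Every vertex of $H'$ in $V_0\setminus\{u\}$ has only one observable, so we also have
$$O_{0;12}O_{0;13}\Omega=-O_{0;13}O_{0;12}\Omega.\tag{14}$$

**Claim.** There are unit vectors $\xi_j\in K_{0j}$, $j=1,2,3$, with the following properties.

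- For $j=2,3$, the vector $O_{0;1j}\Omega$ is, up to a phase, obtained from $\Omega$ by replacing its factors at $01$ and $0j$ with $\xi_1$ and $\xi_j$.
- For each $j$, there is an observable $O$ of party $j$ such that $O\Omega$ has $\xi_j$ as a tensor factor.

*Case $H=K_{2,3}$.* Let $4$ be the other vertex of degree three. For $j=2,3$,
$$O_{0;1j}O_{4;1j}\Omega=\pm O_{1;04}O_{j;04}\Omega.$$
The left side is a product across the edges at $0$ and the edges at $4$. The right side is a product across the three paths from $0$ to $4$. So the vector is a product across all six edges. Take $\xi_j$ to be the factor of $O_{j;04}\Omega$ at $0j$.

*Case $H=K_4$.* Let $hkl$ be a triangle and $m$ the fourth vertex. Apply Lemma 7.1 to the three spaces
$$K_{hk}\otimes K_{hm},\qquad K_{kl}\otimes K_{km},\qquad K_{lh}\otimes K_{lm}.$$
The relation $O_{h;kl}\Omega=\pm O_{l;hk}O_{k;hl}\Omega$ also shows that $O_{h;kl}\Omega$ has the factor $\Omega_{hm}$. Hence $O_{h;kl}\Omega$ is a product across all edges, and it differs from $\Omega$ only at $hk$ and $hl$.

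Since $O_{l;hk}$ does not act on $K_{hk}$, the same relation shows that $O_{h;kl}\Omega$ and $O_{k;hl}\Omega$ have the same factor at $hk$, up to a phase. Call it $\xi^l_{hk}$. The four-cycle $0123$ gives
$$O_{2;13}O_{0;13}\Omega=\pm O_{3;02}O_{1;02}\Omega.$$
Parties 2 and 3 do not act on $K_{01}$, so comparing reduced states there shows that $\xi^3_{01}$ and $\xi^2_{01}$ agree up to a phase. Take $\xi_1=\xi^2_{01}$, $\xi_2=\xi^1_{02}$ and $\xi_3=\xi^1_{03}$. This proves the Claim.

**The contradiction.** By the second part of the Claim, a suitable slice $y_j\in B(K_{0j})$ of an observable of party $j$ satisfies $y_j\Omega_{0j}=\xi_j$. As in Lemma 2.1(a), $y_j$ commutes with the observables of party $0$. The $y_j$ also commute with each other, since they act on different factors.

By the first part of the Claim, $O_{0;1j}\Omega=\lambda_jy_1y_j\Omega$ for some phases $\lambda_j$. Therefore
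$$O_{0;12}O_{0;13}\Omega=\lambda_2\lambda_3\,y_1^2y_2y_3\Omega=O_{0;13}O_{0;12}\Omega.$$
This is a unit vector, which contradicts (14). So $p\notin Q$, while $p\in Q_{\rm inf}$ by Lemma 2.1(c). This completes the proof of Theorem B. ∎

For $G=K_4$, the four parties have binary outputs and $5,3,3,3$ inputs. Since $Q$ is compact, this correlation has positive distance from $Q$. It passes every level of quantum inflation, and it is rejected at a finite level once the swap inequalities are added.
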